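\documentclass[reqno,11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cK}{\mathcal{K}}

\begin{document}

\title[Fluctuations in the spatial-segregation limit]{Gaussian fluctuations in the spatial-segregation limit for exclusion processes with two components}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Two species of exclusion particles on the $d$-dimensional discrete torus kill each other at a diverging rate $K(N)$. The second species may be mobile or immobile. The species segregate, and their densities converge to the solution of a two-phase or one-phase Stefan problem. We prove the central limit theorem around this free boundary problem. It holds in every dimension, for every $K(N)\to\infty$ and on every time interval, provided that the interface has zero volume. The limit is described by the linearized Stefan problem. It is driven by conservative noise in the bulk and, unless reacting particles always die together, by a white noise on the interface. The main tool is an Efron--Stein inequality for the trajectories of the stirring process.
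\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Two substances that destroy each other quickly cannot share a region of space. The basic model of this effect is the system
\[
\partial_tu_i=d_i\Delta u_i-Ku_1u_2,\qquad i=1,2,
\]
with $d_1>0$ and $d_2\ge0$. As $K\to\infty$ the supports of $u_1$ and $u_2$ separate, and $w=u_1-u_2$ converges to the solution of the Stefan problem
\begin{equation}\label{stefan}
\partial_tw=\Delta\beta(w),\qquad \beta(w)=d_1w_+-d_2w_- .
\end{equation}
This was shown in \cite{HHP96} for the one-phase case $d_2=0$, and in \cite{DHMP99,CDHMN04} for the two-phase case $d_2>0$. Unequal monomial reaction terms were studied in \cite{IMMN17} and recently classified in \cite{T26}.

Stefan problems have also been derived from particle systems, for instance in \cite{F99,GQ00,LV06}. The fast-reaction limit itself was carried out at the microscopic level by De Masi, Funaki, Presutti and Vares \cite{DMFPV19} for two mobile species of exclusion particles. Hayashi \cite{H20} treated an immobile second species and obtained vanishing, moving and immovable interfaces. Both papers use the relative entropy method and assume $K\le\delta\sqrt{\log N}$, where $N$ is the side length of the lattice.

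These results are laws of large numbers. They recover the PDE and keep no trace of the randomness of the interface. Much less is known at the next order. Even without an interface, the entropy approach to non-equilibrium fluctuations has been limited to $d=1$ \cite{CY92} and to $d\le3$ \cite{JM18,LS26}. For Glauber--Kawasaki dynamics with a diverging reaction rate, Funaki, Landim and Sethuraman \cite{FLS24} found the fluctuations of a flat stationary interface when $d\le2$ and $K\le\delta\sqrt{\log N}$. Central limit theorems for moving boundaries are known for some systems of independent particles, such as internal DLA \cite{JLS14} and the supercooled Stefan problem on the line \cite{BFH26}.

In this paper we prove the central limit theorem for the moving interface (Theorem \ref{main}). Our family of processes contains the model of \cite{DMFPV19} and the moving-interface model of \cite{H20} with $m=1$. There is no restriction on the dimension, on the time horizon or on the growth of $K$. The interface may be singular and may change its topology, as long as it has zero space-time volume. We verify this last condition for a large class of data in the one-phase case and for generic data in the two-phase case (Theorem \ref{thmB}). We know of no earlier central limit theorem for these models. The non-constant reaction rates of \cite{H20} are not treated here.

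The difficulty is the Boltzmann--Gibbs principle. We must linearize $\beta$, which has a corner exactly at the interface, to precision $o(N^{-d/2})$. We do this without comparing the law of the process with a product measure. Instead we prove that the variance of any functional of exclusion trajectories is bounded by the squared effects of deleting single particles (Theorem \ref{ES}). In a suitable construction of the dynamics, deleting a particle creates a discrepancy whose total mass is conserved. We then show that this discrepancy has the type of the phase in which it lies, and that it does not concentrate on null sets. These qualitative facts are enough.

Several ingredients adapt known ideas. The proof of Theorem \ref{ES} follows the local-to-global principle of spectral independence \cite{ALO20} in the form of a localization scheme \cite{CE22}. The constant $2$ in Lemma \ref{two} has an analogue for matchings in \cite{AASV21}. Discrepancies, or tracers, are used for annihilating independent walks in \cite{CRS18,JJLS23}. The pair functional of Lemma \ref{pair} is related to those of \cite{LN80,HR07}.

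Section \ref{sec:model} gives the model and the results, and Section \ref{sec:strategy} reduces the main theorem to a probabilistic part and a PDE part. The probabilistic part consists of the variance inequality (Section \ref{sec:ES}), estimates on the densities (Section \ref{sec:est}) and the Boltzmann--Gibbs principle (Section \ref{sec:BG}). The PDE part is carried out in Section \ref{sec:case1} for two phases and in Section \ref{sec:case2} for one phase.

\begin{remark}
Statements labelled \emph{Proposition} are quoted from the literature.
\end{remark}

\section{Our model and results}\label{sec:model}

\subsection{Microscopic model}
Let $\T^d_N=(\mathbb Z/N\mathbb Z)^d$. A configuration is a pair $\eta=(\eta_1,\eta_2)$ with $\eta_i\in\{0,1\}^{\T_N^d}$. Let $L_i$ be the generator that exchanges $\eta_i(x)$ and $\eta_i(y)$ at rate one across each edge $\{x,y\}$. Fix $\kappa\in[0,1]$, write $\eta_i^x$ for $\eta_i$ flipped at $x$, and set
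\[
\begin{aligned}
L_GF(\eta)=\sum_x\eta_1(x)\eta_2(x)\Big\{&\kappa\big[F(\eta_1^x,\eta_2^x)-F(\eta)\big]\\
&+(1-\kappa)\big[F(\eta_1^x,\eta_2)+F(\eta_1,\eta_2^x)-2F(\eta)\big]\Big\}.
\end{aligned}
\]
Thus each of two particles sharing a site dies at rate one, and they die together at rate $\kappa$. Let $\eta_t=(\eta_{1,t},\eta_{2,t})$ be the Markov process generated by
\[
L_N=N^2(d_1L_1+d_2L_2)+KL_G,\qquad d_1>0,\quad d_2\ge0 .
\]
We distinguish \textbf{Case 1} ($d_2>0$) and \textbf{Case 2} ($d_2=0$). Case 1 with $\kappa=1$ is the model of \cite{DMFPV19}. Case 2 with $\kappa=0$ is the model of \cite{H20} with $c_1=c_2\equiv1$. We make the following assumptions.

\begin{description}
\item[\textmd{(A1)}] A function $w_0\in L^\infty(\T^d)$ with $\rho_*:=\|w_0\|_\infty<1$ is given, and $u_{1,0}=(w_0)_+$, $u_{2,0}=(w_0)_-$. The variables $\eta_{i,0}(x)$ are independent. The mean of $\eta_{i,0}(x)$ is the average of $u_{i,0}$ over the cube of side $1/N$ centred at $x/N$.
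\item[\textmd{(A2)}] $K=K(N)\ge1$ and $K(N)\to\infty$.
\end{description}

We write $(f,g)_N=N^{-d}\sum_xf(x)g(x)$, where a function on $\T^d$ is evaluated at $x/N$. We also put $Q_T=[0,T]\times\T^d$ and $\chi(u)=u(1-u)$, and abbreviate $L^2(0,T;H^1(\T^d))$ to $L^2H^1$.

\subsection{Hydrodynamic limit}

\begin{proposition}[\cite{BC79,CDHMN04,V07}]\label{wp}
Equation \eqref{stefan} with initial function $w_0$ has a unique bounded distributional solution. It satisfies $w\in C([0,\infty);L^1(\T^d))$, $|w|\le\rho_*$ and $\beta(w)\in L^2H^1$ for every $T$.
\end{proposition}

Set $u_1=w_+$ and $u_2=w_-$. These are the limiting densities (Theorem \ref{LLN}). The \emph{reaction measure} $r=d_1\Delta u_1-\partial_tu_1$ acts on $H\in H^1(Q_T)$ by
\begin{equation}\label{r}
r_T(H)=\int_{\T^d}\big(u_{1,0}H(0)-u_1(T)H(T)\big)+\iint_{Q_T}\big(u_1\partial_tH-d_1\nabla u_1\cdot\nabla H\big).
\end{equation}
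The \emph{phase} $D_i$ is the set of points of $[0,\infty)\times\T^d$ having a relative neighbourhood on which $\operatorname{ess\,inf}u_i>0$. The \emph{interface} $\Gamma$ is the complement of $D_1\cup D_2$. We shall see that $r$ is a non-negative measure carried by $\Gamma$. Our only assumption on the interface is the following.

\begin{description}
\item[\textmd{(B)}] $\Gamma\cap Q_T$ has Lebesgue measure zero.
\end{description}

\subsection{Fluctuations}
Put $u_i^N(t,x)=\E\eta_{i,t}(x)$ and define the fluctuation fields
\[
Y^N_{i,t}(\varphi)=N^{d/2}\big(\eta_{i,t}-u_i^N(t),\varphi\big)_N,\qquad Y^N_t=Y^N_{1,t}-Y^N_{2,t}.
\]
For $\varphi\in C^\infty(\T^d)$ and $f=(f_1,f_2)\in C^\infty(Q_T)^2$ let
\[
Z^N(\varphi,f)=Y^N_T(\varphi)+\int_0^T\big\{Y^N_{1,t}(f_1(t))-Y^N_{2,t}(f_2(t))\big\}\,dt .
\]
The limiting variance is expressed through the adjoint of the linearized Stefan problem.

\begin{definition}\label{adj}
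A function $\psi\in H^1(Q_T)\cap L^\infty(Q_T)$ solves the \emph{adjoint problem} with data $(\varphi,f)$ if the following hold.
\begin{enumerate}
\item $\psi(T)=\varphi$.
\item For $i=1,2$, the distribution $g_i[\psi]:=\partial_t\psi+d_i\Delta\psi+f_i$ vanishes in $D_i\cap\{0<t<T\}$.
\item $\Delta\psi\in L^2(Q_T)$ in Case 1, and $\partial_t\psi\in L^2H^1$ in Case 2.
\end{enumerate}
\end{definition}

Condition (3) is the weak form of the interface conditions. For such $\psi$ define
\[
\mathcal V(\psi)=\sum_{i=1}^2\int_{\T^d}\chi(u_{i,0})\psi(0)^2+\sum_{i=1}^22d_i\iint_{Q_T}\chi(u_i)|\nabla\psi|^2+2(1-\kappa)\,r_T(\psi^2).
\]

\begin{theorem}[Gaussian fluctuations]\label{main}
Let $d\ge1$, $T>0$ and $\kappa\in[0,1]$, and assume {\rm(A1)}, {\rm(A2)} and {\rm(B)}. For all smooth data $(\varphi,f)$ the adjoint problem has a unique solution $\psi$, and
\[
Z^N(\varphi,f)\longrightarrow\mathcal N\big(0,\mathcal V(\psi)\big)
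\]
in law and with all moments. Moreover, $(Y^N_t)_{t\le T}$ converges in law in $D([0,T];\mathcal D'(\T^d))$ to a continuous centred Gaussian process.
\end{theorem}

By linearity the convergence is joint in any finite family of data. The formula for $\mathcal V$ is the dual formulation of the equation
\[
\partial_tY=\Delta(d_1Y_1-d_2Y_2)+\sum_{i=1}^2\nabla\cdot\Big(\sqrt{2d_i\chi(u_i)}\,\dot W_i\Big)+\sqrt{2(1-\kappa)\,r}\;\dot W_0 .
\]
Here $Y=Y_1-Y_2$, the field $Y_i$ lives on the $i$-th phase, and the $\dot W_i$ are independent white noises. The limit does not depend on how fast $K$ diverges. It does depend on $\kappa$, which is invisible in the law of large numbers. In particular, the killing mechanism of \cite{H20} produces a noise on the interface and that of \cite{DMFPV19} does not.

\begin{remark}
In Case 2 let $\tau_x$ be the time at which the type-$2$ particle at $x$ dies, with $\tau_x=0$ if there is none. If $H$ is smooth and $H(0,\cdot)=0$, then
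\[
N^{-d/2}\sum_x\big\{H(\tau_x\wedge T,x/N)-\E H(\tau_x\wedge T,x/N)\big\}=\int_0^TY^N_{2,t}(\partial_tH)\,dt .
\]
So Theorem \ref{main} contains a central limit theorem for the arrival times of the interface.
\end{remark}

Condition (B) holds for classical solutions, and also in the following situations.

\begin{theorem}[Volume of the interface]\label{thmB}\leavevmode
\begin{enumerate}
\item In Case 1, fix any $w_0$ with $\|w_0\|_\infty<1$. Then {\rm(B)} holds for the initial function $w_0+c$, for all but countably many constants $c$ with $|c|<1-\|w_0\|_\infty$.
\item In Case 2, suppose that $w_0$ is locally bounded above by negative constants on an open set $O$, and that $w_0>0$ a.e.\ outside $O$. Then {\rm(B)} holds for every $T$.
\end{enumerate}
\end{theorem}

\section{Strategy of proof}\label{sec:strategy}

\subsection{A construction with conserved masses}\label{sec:constr}
All constants below are uniform in $\kappa\in(0,1]$. If $\kappa=0$ we replace it by $e^{-N}/K$. The two processes can be coupled to agree on a bounded time interval with probability $1-O(N^de^{-N})$, so we may assume $\kappa>0$.

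Let $I=\{1,2\}\times\T^d_N$ be a set of \emph{labels}. The label $a=(i,x)$ has type $i$ and starts at $x$. For each type $i$ and each edge, an independent Poisson clock of rate $d_iN^2$ exchanges the two labels of type $i$ on that edge. Let $X_a$ be the resulting path of $a$.

Independently, each label receives a \emph{mark} $\mu_a$. It consists of a mass $m_a$ with
\[
\PP(m_a=k\kappa)=\kappa(1-\kappa)^{k-1},\qquad k\ge1,
\]
and, if $a$ has type $1$, of a Poisson clock of rate $K/\kappa$. Note that $\E m_a=1$, $\Var m_a\le1$, and all moments of $m_a$ are bounded uniformly in $\kappa$. Put $\omega_a=(X_a,\mu_a)$.

Given $A\subset I$, start the labels $a\in A$ with mass $m_a$ and the others with mass zero. When the clock of a type-$1$ label rings, and both this label and the type-$2$ label at its site have positive mass, each of the two loses mass $\kappa$. Let $m^A_{i,t}(x)$ be the mass of type $i$ at $(t,x)$, and let $\eta^A_{i,t}(x)=\one\{m^A_{i,t}(x)>0\}$. These fields are functions of $(\omega_a)_{a\in A}$.

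By the lack of memory of the geometric law, each loss kills the two particles independently with probability $\kappa$. Hence $\eta^A$ has generator $L_N$, and
\begin{equation}\label{memory}
\text{given $\eta^A_t$, the positive masses at time $t$ are independent copies of $m_a$.}
\end{equation}
Finally, let $S\subset I$ contain each label $a=(i,x)$ with probability $\rho_a=u_i^N(0,x)\le\rho_*$, independently of each other and of $\omega$. Our process is $\eta=\eta^S$.

\subsection{The four ingredients}
The first ingredient concerns only the stirring paths and the marks.

\begin{theorem}[Efron--Stein inequality for stirring]\label{ES}
For each $A\subset I$ let $F_A$ be a square integrable function of $(\omega_a)_{a\in A}$. Then
\[
\Var F_S\le\frac1{1-\rho_*}\;\E\sum_{a\in S}\big(F_S-F_{S\setminus a}\big)^2 .
\]
\end{theorem}

Let $\Delta^N$ be $N^2$ times the lattice Laplacian. Since $L_G(\eta_1(x)-\eta_2(x))=0$, for smooth $\psi$ the process
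\[
\begin{aligned}
M^N_t(\psi)={}&Y^N_t(\psi(t))-Y^N_0(\psi(0))\\
&-\int_0^t\big\{Y^N_{1,s}(\partial_s\psi+d_1\Delta^N\psi)-Y^N_{2,s}(\partial_s\psi+d_2\Delta^N\psi)\big\}ds
\end{aligned}
\]
is a martingale.

\begin{theorem}\label{LLN}
Assume {\rm(A1)} and {\rm(A2)}.
\begin{enumerate}
\item $\|Y^N_{i,t}(g)\|_{L^k(\PP)}\le C_k\|g\|_\infty$ for all $k$, $t$, $N$ and all $g:\T^d_N\to\mathbb R$.
\item $(u_i^N(t),\varphi)_N\to\int u_i(t)\varphi$ for every $t$ and every continuous $\varphi$.
\item For smooth $\psi$, the martingale $M^N(\psi)$ converges in law to a continuous Gaussian martingale, and $Y_0^N(\psi(0))+M^N_T(\psi)\to\mathcal N(0,\mathcal V(\psi))$ in law.
\end{enumerate}
\end{theorem}

The next theorem is the PDE part.

\begin{theorem}\label{PDE}
Assume {\rm(B)}. The adjoint problem has a unique solution $\psi$. There are uniformly bounded functions $\psi^n\in C^\infty(Q_T)$ with $\psi^n(T)=\varphi$ such that, with $g_i^n=g_i[\psi^n]$,
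\[
\psi^n\to\psi\ \text{ in }H^1(Q_T),\qquad g_i^n\to0\ \text{ in }L^2(D_i\cap Q_T),\quad i=1,2.
\]
In Case 2, moreover, $|g_2^n|$ converges in $L^2H^1$ to an element of the closure of $C_c^\infty(D_1)$.
\end{theorem}

\begin{theorem}[Boltzmann--Gibbs principle]\label{BG}
Assume {\rm(A1)}, {\rm(A2)} and {\rm(B)}, and let $g^n=(g_1^n,g_2^n)$ be as in Theorem \ref{PDE}. Then
\[
\lim_{n\to\infty}\limsup_{N\to\infty}\E\big[Z^N(0,g^n)^2\big]=0 .
\]
\end{theorem}

\subsection{Proof of Theorem \ref{main}}
By Theorem \ref{LLN}(1), replacing $\Delta^N\psi^n$ by $\Delta\psi^n$ in $M^N(\psi^n)$ costs $o(1)$ in $L^2(\PP)$ as $N\to\infty$. Therefore
\[
Z^N(\varphi,f)=Y^N_0(\psi^n(0))+M^N_T(\psi^n)+Z^N(0,g^n)+o(1).
\]
The $\psi^n$ are uniformly bounded and converge in $H^1(Q_T)$, so $(\psi^n)^2\to\psi^2$ in $H^1(Q_T)$. Hence $\mathcal V(\psi^n)\to\mathcal V(\psi)$. Theorems \ref{LLN}(3) and \ref{BG} now give the convergence in law. The moments converge by Theorem \ref{LLN}(1).

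For the last assertion, write $Y^N_t(\varphi)$ as the sum of $Y^N_0(\varphi)$, $M_t^N(\varphi)$ and a time integral. The increments of the integral have second moment at most $C|t-s|^2$. So $Y^N(\varphi)$ is tight with continuous limit points, and $Y^N$ is tight by Mitoma's criterion \cite{M83}. Taking $f_1=f_2$ above identifies the law of $\int_0^TY_t(f_1(t))dt$ for every limit point $Y$ and every smooth $f_1$. This determines the law of $Y$ and shows that it is Gaussian. \qed

\section{Proof of Theorem \ref{ES}}\label{sec:ES}

\subsection{The variance inequality}
Let $\mathcal F_A=\sigma(\omega_a:a\in A)$. The paths are not independent, but each exchange moves only two of them. This gives the following bound under any conditioning.

\begin{lemma}\label{two}
Let $A\subset I$, and for $a\notin A$ let $\gamma_a\in L^2(\mathcal F_{A\cup a})$. Then
\[
\Var\Big(\sum_{a\notin A}\gamma_a\,\Big|\,\mathcal F_A\Big)\le2\sum_{a\notin A}\Var(\gamma_a\mid\mathcal F_A).
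\]
\end{lemma}

\begin{proof}
Take two independent copies $\mathcal N$, $\mathcal N'$ of the stirring clocks. At time $s$, use $\mathcal N$ for type $i$ on the edges that touch a type-$i$ label of $A$ at time $s-$, and use $\mathcal N'$ otherwise. This choice is predictable, so the resulting clocks have the original law. The paths of $A$ are functions of $\mathcal N$, and the rings of $\mathcal N$ that are used are exactly the jumps of these paths. Hence, given $\mathcal F_A$, the other paths are functions of the independent Poisson process $\mathcal N'$.

Condition on $\mathcal F_A$ and on all marks. The Clark--Ocone formula for Poisson processes \cite{LP11} gives
\[
\gamma_a=\E[\gamma_a\mid\mathcal F_A,\mu_a]+\sum_{i,e}\int H_a(s,i,e)\,d\widetilde{\mathcal N}'_{i,e}(s).
\]
Here $\widetilde{\mathcal N}'$ is the compensated process, and $H_a(s,i,e)$ is the expected change of $\gamma_a$, given the past, when a ring of type $i$ is added on the edge $e$ at time $s$. Such a ring leaves the whole path $X_a$ unchanged unless $a$ has type $i$ and $X_a(s-)\in e$. So at most two of the $H_a(s,i,e)$ are non-zero, and $(\sum_aH_a)^2\le2\sum_aH_a^2$.

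The terms $\E[\gamma_a\mid\mathcal F_A,\mu_a]$ are independent given $\mathcal F_A$, and they are orthogonal to the stochastic integrals. The It\^o isometry concludes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ES}]
We reveal $S$ gradually. Let $V_a$ be independent uniform variables on $[0,1]$, and put $S_s=\{a:V_a\le s\rho_a\}$ for $s\in[0,1]$, so that $S=S_1$. A label outside $S_s$ enters at rate $\lambda_a=\rho_a/(1-s\rho_a)$. Given $S_s$, such labels belong to $S$ independently with probabilities $q_a=(1-s)\lambda_a$. Define
\[
G_s(A)=\E[F_S\mid S_s=A,\mathcal F_A],\qquad \gamma_a=G_s(A\cup a)-G_s(A),\qquad R(s)=\E\big[(F_S-G_s(S_s))^2\big].
\]
Then $R$ is smooth on $[0,1]$, $R(0)=\Var F_S$ and $R(1)=0$. The process $G_s(S_s)$ is a martingale of finite variation, which jumps by $\gamma_a$ when $a$ enters. Thus
\begin{equation}\label{Rprime}
-R'(s)=\E\sum_{a\notin S_s}\lambda_a\gamma_a^2 .
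\end{equation}

Fix $s<1$, and let $\E'$ denote expectation given $S_s=A$ and $\mathcal F_A$. Put
\[
W=\sum_{a\notin A}\one_{\{a\in S\}}\gamma_a,\qquad J=\sum_{a\notin A}q_a\E'\gamma_a^2 .
\]
If we condition further on $a\in S$ and on $\omega_a$, the mean of $F_S$ becomes $G_s(A\cup a)$. Therefore $\E'[(F_S-G_s(A))W]=J$. Next, condition on all of $\omega$ and use Lemma \ref{two}:
\[
\Var'W\le\sum_aq_a(1-q_a)\E'\gamma_a^2+2\sum_aq_a^2\E'\gamma_a^2\le(1+q_*)J,\qquad q_*=\frac{(1-s)\rho_*}{1-s\rho_*}.
\]
The Cauchy--Schwarz inequality gives $J\le(1+q_*)\Var'F_S$. Taking expectations and using \eqref{Rprime}, we obtain
\[
-R'(s)\le\Big(\frac1{1-s}+\frac{\rho_*}{1-s\rho_*}\Big)R(s).
\]
So $R(s)/\big((1-s)(1-s\rho_*)\big)$ is non-decreasing, and $R(0)\le-R'(1)/(1-\rho_*)$. Finally,
\[
-R'(1)=\sum_a\frac{\rho_a}{1-\rho_a}\E\big[\one_{\{a\notin S\}}(F_{S\cup a}-F_S)^2\big]=\E\sum_{a\in S}(F_S-F_{S\setminus a})^2 .\qedhere
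\]
\end{proof}

\subsection{Deleting one particle}
For $a\in S$ define the \emph{discrepancies}
\[
\zeta^a_{i,t}(x)=\big|m^S_{i,t}(x)-m^{S\setminus a}_{i,t}(x)\big|,\qquad \xi^a_{i,t}(x)=\big|\eta^S_{i,t}(x)-\eta^{S\setminus a}_{i,t}(x)\big|,
\]
and write $\E_a[\,\cdot\,]=\E[\,\cdot\,;a\in S]$.

\begin{lemma}\label{mono}
If $a\in S$ has type $1$, then $m_1^S\ge m_1^{S\setminus a}$ and $m_2^S\le m_2^{S\setminus a}$ at all times and sites. If $a$ has type $2$, both inequalities are reversed. Moreover,
\[
\sum_{i,x}\zeta^a_{i,t}(x)=m_a,\qquad \E_a\xi^a_{i,t}(x)=\E_a\zeta^a_{i,t}(x).
\]
\end{lemma}

\begin{proof}
Consider two systems with $m_1\ge m_1'$ and $m_2\le m_2'$. Stirring preserves this order, and so does a reaction that occurs in both systems. If a reaction occurs only in the first system, then $m_1'=0$ at that site. If it occurs only in the second, then $m_2=0$ there. All masses are multiples of $\kappa$, so the order is preserved in both cases.

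The first identity follows because $\sum_x(m_1-m_2)(x)$ is conserved. The second follows from the order and \eqref{memory}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{LLN}(1)]
Let $\|g\|_\infty\le1$, and let $F=F_S$ be $\sum_xm^S_{i,t}(x)g(x)$ minus its mean. By Lemma \ref{mono}, deleting $a$ changes $F$ by at most $m_a$. It therefore changes $F^k$ by at most $km_a(|F|+m_a)^{k-1}$. Theorem \ref{ES} and H\"older's inequality give
\[
\|F\|_{2k}^{2k}\le(\E F^k)^2+C_kN^d\big(\|F\|_{2k}^{2k-2}+1\big).
\]
Induction along $k=1,2,4,\dots$ yields $\|F\|_k\le C_kN^{d/2}$. By \eqref{memory} we have $N^{d/2}Y^N_{i,t}(g)=\E[F\mid\eta_t]$, and Jensen's inequality finishes the proof.
\end{proof}

\section{Several estimates on the densities}\label{sec:est}

Throughout, $N$ is large and $\{i,j\}=\{1,2\}$. Constants may depend on the time horizon, on cut-off functions and on compact sets. Put
\[
\varepsilon=K^{-1}+N^{-1/2},\qquad r^N(t,x)=K\,\E[\eta_{1,t}(x)\eta_{2,t}(x)] .
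\]
Then
\begin{equation}\label{one}
\partial_tu_i^N=d_i\Delta^Nu_i^N-r^N,\qquad\int_0^\infty(r^N,1)_N\,dt\le1 .
\end{equation}

Let $P_h=e^{h\Delta^N}$, with kernel $p_h$, and let $G_h=h^{-1}\int_0^hP_s\,ds$. Thus $h\Delta^NG_h=P_h-1$. For a unit vector $e$ write $\nabla_e^Nf(x)=N(f(x+e)-f(x))$. We use the following standard random walk estimates, valid for $N^{-1/2}\le h\le1$, $0<s\le h$, $\delta>0$ and $k\ge1$:
\begin{equation}\label{heat}
\begin{gathered}
p_h\le C(N\sqrt h)^{-d},\qquad p_h(x)\ge c(N\sqrt h)^{-d}\ \text{ for }|x|\le2N\sqrt h,\\
\sum_x|\nabla^N_ep_s(x)|\le Cs^{-1/2},\qquad\sum_{|x|>\delta N}p_s(x)\le C_{k,\delta}h^k .
\end{gathered}
\end{equation}
Since $N^dp_h\le CN^{d/4}$, Theorem \ref{LLN}(1) and a union bound give, for $|\phi|\le1$ and each $t$,
\begin{equation}\label{conc}
\PP\Big(\max_x\big|P_h(\phi\eta_{i,t})(x)-P_h(\phi u_i^N(t))(x)\big|>N^{-1/8}\Big)\le C_kN^{-k}.
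\end{equation}

\subsection{A pair identity}
The next identity compares the contacts of the two species at distance $0$ and at distance $N\sqrt h$. It holds for every value of $K$.

\begin{lemma}\label{pair}
Let $\phi\ge0$ be smooth, let $N^{-1/2}\le h\le1$, and put $\Phi=(\phi\eta_i,G_h\eta_j)_N$. Then
\[
h(\partial_t+L_N)\Phi=(d_1+d_2)\big[(\phi\eta_i,P_h\eta_j)_N-(\phi,\eta_1\eta_2)_N\big]+\mathcal E-hK\mathcal R,
\]
where
\[
0\le\mathcal R\le(\eta_1\eta_2,\phi+G_h\phi)_N,\qquad|\mathcal E|\le C\sqrt h\,(\eta_i,\one_B)_N,
\]
and $B$ is the closed $1/N$-neighbourhood of $\supp\phi$. If $\phi\equiv1$, then $\mathcal E=0$. Changing one occupation variable changes $\Phi$, $\mathcal R$ and $\mathcal E/\sqrt h$ by at most $CN^{-d}$.
\end{lemma}

\begin{proof}
The stirring contributes $d_i(\eta_i,\Delta^N(\phi G_h\eta_j))_N+d_j(\phi\eta_i,\Delta^NG_h\eta_j)_N$ to $L_N\Phi$. The product rule gives the identity with
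\[
\begin{aligned}
\mathcal E&=h\Big(\eta_i,\ (\partial_t\phi+d_i\Delta^N\phi)G_h\eta_j+d_i\sum_{|e|=1}\nabla^N_e\phi\,\nabla^N_eG_h\eta_j\Big)_N,\\
\mathcal R&=-L_G\Phi=\big(\eta_1\eta_2,\ \phi G_h\eta_j+G_h(\phi\eta_i)-\kappa\phi\,G_h(0,0)\big)_N .
\end{aligned}
\]
We have $\mathcal R\ge0$ because $\Phi$ is increasing in $\eta$. The other bounds follow from \eqref{heat}, by which $G_h$ and $\sqrt h\,\nabla_e^NG_h$ are uniformly bounded on $\ell^1$ and on $\ell^\infty$.
\end{proof}

\subsection{Proof of Theorem \ref{LLN}(2) and (3)}
Let $\jmath$ be a smooth even probability density supported in the unit ball, and put $\jmath_\ell=\ell^{-d}\jmath(\cdot/\ell)$.

\begin{lemma}\label{rate}
We have $u_1^N\to u_1$ weakly on $Q_T$. For $t\le T$ and $\varphi\in C^1(\T^d)$,
\[
\Big|\big(u_1^N(t)-u_2^N(t),\varphi\big)_N-\int w(t)\varphi\Big|\le C\sqrt\varepsilon\,\|\varphi\|_{C^1}.
\]
\end{lemma}

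\begin{proof}
Take $\ell=N^{-1/4}$, and put $\tilde\eta_i(t,\theta)=(\eta_{i,t},\jmath_\ell(\theta-\cdot))_N$ and $\tilde u_i=\E\tilde\eta_i$. Lemma \ref{pair} with $\phi\equiv1$ and $h=\ell^2$, together with \eqref{one}, gives
\[
\int_0^T\E(\eta_1,P_h\eta_2)_N\,dt\le C(K^{-1}+h)=C\varepsilon .
\]
By \eqref{heat}, $\int\tilde\eta_1\tilde\eta_2\,d\theta\le C(\eta_1,P_h\eta_2)_N$. By Theorem \ref{LLN}(1), the covariance of $\tilde\eta_1$ and $\tilde\eta_2$ is $O(N^{-d}\ell^{-2d})=O(\varepsilon)$. Hence $\iint_{Q_T}\tilde u_1\tilde u_2\le C\varepsilon$.

Let $\delta_i=\tilde u_i-u_i$. The function $\delta_1-\delta_2$ is bounded and has mean zero. Its $H^{-1}$ norm at time zero is $O(\ell)$. By \eqref{one} and Taylor's formula,
\[
\partial_t(\delta_1-\delta_2)=\Delta(d_1\delta_1-d_2\delta_2)+O(N^{-2}\ell^{-4}).
\]
Since $u_1u_2=0$, we have $\delta_1\delta_2\le\tilde u_1\tilde u_2$. Testing with $(-\Delta)^{-1}(\delta_1-\delta_2)$ therefore gives
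\[
\frac12\frac d{dt}\|\delta_1-\delta_2\|_{H^{-1}}^2+\int(d_1\delta_1^2+d_2\delta_2^2)\le(d_1+d_2)\int\tilde u_1\tilde u_2+\frac CN .
\]
So $\sup_{t\le T}\|\delta_1-\delta_2\|^2_{H^{-1}}+\|\delta_1\|^2_{L^2(Q_T)}\le C\varepsilon$. Removing the mollifier costs at most $C\ell\|\varphi\|_{C^1}$.
\end{proof}

By \eqref{one} and Lemma \ref{rate}, the measures $r^N$ converge vaguely on $[0,\infty)\times\T^d$ to the non-negative measure $r=d_i\Delta u_i-\partial_tu_i$. This measure charges no time slice, because $t\mapsto\int u_1(t)$ is continuous. Passing to the limit in the integrated form of \eqref{one} proves Theorem \ref{LLN}(2), and shows that
\begin{equation}\label{rconv}
\int_0^t(r^N,H)_N\,ds\longrightarrow r_t(H)\qquad\text{for smooth }H .
\end{equation}
In Case 2 we have $\partial_tu_2=-r\le0$. Thus $u_2$ is non-increasing in time, and
\begin{equation}\label{down}
(t,\theta)\in D_2\ \text{ implies }\ [0,t]\times\{\theta\}\subset D_2\qquad\text{(Case 2).}
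\end{equation}

For part (3) we use the replacement lemma for the exclusion process without reaction. Let $\sigma^{\delta N}(x)$ denote the average of $\sigma\in\{0,1\}^{\T_N^d}$ over the box of radius $\delta N$ around $x$. For continuous $H$ and a unit vector $e$, put
\[
V_\delta(s,\sigma)=N^{-d}\sum_xH(s,x/N)\big[(\sigma(x+e)-\sigma(x))^2-2\chi(\sigma^{\delta N}(x))\big].
\]

\begin{proposition}[{\cite[Chapter 10]{KL99}}]\label{repl}
For the symmetric simple exclusion process $\sigma_s$ speeded up by $d_iN^2$, with $d_i>0$, and for every $t>0$,
\[
\lim_{\delta\to0}\limsup_{N\to\infty}\max_{\sigma_0}\E_{\sigma_0}\Big|\int_0^tV_\delta(s,\sigma_s)\,ds\Big|=0 .
\]
\end{proposition}

\begin{proof}[Proof of Theorem \ref{LLN}(3)]
The jumps of $M^N(\psi)$ are $O(N^{-d/2})$. With $e_1,\dots,e_d$ the coordinate vectors, its predictable bracket at time $t$ is
\[
\begin{aligned}
&\sum_{i=1}^2\sum_{k=1}^dd_i\int_0^t\big((\nabla^N_{e_k}\psi)^2,(\eta_{i,s}(\cdot+e_k)-\eta_{i,s})^2\big)_N\,ds\\
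&\qquad+2(1-\kappa)K\int_0^t(\psi^2,\eta_{1,s}\eta_{2,s})_N\,ds .
\end{aligned}
\]
By Dynkin's formula for $(\eta_{1,t},\psi^2)_N$, the quantity $K\int_0^t(\psi^2,\eta_1\eta_2)_N\,ds$ is a sum of linear functionals of $\eta_1$ and a martingale. The martingale has variance $O(N^{-d})$ by \eqref{one}. By part (1) and \eqref{rconv}, this quantity converges in probability to $r_t(\psi^2)$.

For the first term, let $d_i>0$ and split $[0,t]$ into $n$ equal intervals. On each interval, compare $\eta_i$ with the process that starts from the same configuration and uses the same stirring, but has no reaction. The number of sites where they differ is the number of type-$i$ deaths so far in that interval. There are at most $N^d$ such deaths in total, and changing one site changes $V_\delta$ by $O(N^{-d})$. Proposition \ref{repl} thus gives
\[
\limsup_{\delta\to0}\limsup_{N\to\infty}\E\Big|\int_0^tV_\delta(s,\eta_{i,s})\,ds\Big|\le\frac Cn
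\]
for every $n$. By parts (1) and (2), the box averages of $\eta_i$ converge to those of $u_i$. Letting $\delta\to0$, we find that the first term converges in probability to $\sum_i2d_i\int_0^t\!\int\chi(u_i)|\nabla\psi|^2$.

The limiting bracket is deterministic and continuous. By the martingale central limit theorem, $M^N(\psi)$ converges to a Gaussian martingale and is asymptotically independent of $\eta_0$. Finally, $Y_0^N(\psi(0))$ is a sum of independent terms, and Lindeberg's theorem applies.
\end{proof}

\subsection{The minority species}
We now show that type $i$ is extremely rare inside the phase $D_j$. Put $h_0=\varepsilon^{1/(2d+2)}$, and let $\cK\subset D_j$ be compact. By \eqref{heat},
\[
P_{h_0}u_j^N(t)(x)\ge c\,\big(u_j^N(t)-u_i^N(t),\jmath_{\sqrt{h_0}}(x/N-\cdot)\big)_N ,
\]
and the mollifier has $C^1$ norm $O(\varepsilon^{-1/4})$. Lemma \ref{rate} therefore gives
\begin{equation}\label{lower}
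P_{h_0}u_j^N\ge c>0\quad\text{on }\cK .
\end{equation}

\begin{lemma}\label{rare}
For every compact $\cK\subset D_j$ and every $k$,
\[
\int(u_i^N+r^N,\one_\cK)_N\,dt=O(\varepsilon^k).
\]
\end{lemma}

\begin{proof}
Put $J(\cK)=\int(u_i^N,\one_\cK)_N\,dt$. Choose $\phi,\phi'\in C_c^\infty(D_j)$ with values in $[0,1]$, such that $\phi=1$ on $\cK$ and $\phi'=1$ near $\supp\phi$. Let $\cK'\subset D_j$ be a compact neighbourhood of $\supp\phi'$.

These sets may touch $t=0$. In that case (A1) and the time continuity of $w$ show that no type-$i$ particle starts in $\cK'$. So no boundary terms appear below. From \eqref{one},
\begin{equation}\label{rJ}
\int(r^N,\phi')_N\,dt=\int\big(u_i^N,\partial_t\phi'+d_i\Delta^N\phi'\big)_N\,dt\le CJ(\cK').
\end{equation}
By \eqref{conc} and \eqref{lower},
\[
cJ(\cK)\le\int\E(\phi\eta_i,P_{h_0}\eta_j)_N\,dt+O(N^{-k}).
\]
Apply Lemma \ref{pair} with $h=h_0$ to the right-hand side. Using $G_{h_0}\phi\le\phi'+O(\varepsilon^k)$ and \eqref{rJ}, we obtain
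\[
J(\cK)\le C\big(K^{-1}+\sqrt{h_0}+h_0\big)J(\cK')+O(\varepsilon^k).
\]
The factor in front of $J(\cK')$ is bounded by a positive power of $\varepsilon$. Iterating over finitely many nested compact sets gives $J(\cK)=O(\varepsilon^k)$ for every $\cK$. The bound for $r^N$ then follows from \eqref{rJ}.
\end{proof}

In particular $r$ is carried by $\Gamma$. When $K$ is not too large, we can also push \eqref{lower} below the reaction scale $1/K$.

\begin{lemma}\label{fine}
Suppose that $K\le N^{1/4}$, and put $h=K^{-2}$. On every compact $\cK\subset D_j$ we have $P_hu_j^N\ge c>0$.
\end{lemma}

\begin{proof}
Here $N^{-1/2}\le h\le h_0$ and $\varepsilon\le2/K$. Let $(t,x/N)\in\cK$. Put $\tau=\min\{t,(h_0-h)/d_j\}$, with $\tau=t$ if $d_j=0$. By \eqref{one},
\[
P_hu_j^N(t)=P_{h+d_j\tau}u_j^N(t-\tau)-\int_0^\tau P_{h+d_js}\,r^N(t-s)\,ds .
\]
For a small fixed $\delta$, the cylinder $[t-\tau,t]\times\overline{B_\delta(x/N)}$ lies in a fixed compact set $\cK'\subset D_j$. This holds because $\tau\to0$ if $d_j>0$, and by \eqref{down} if $d_j=0$.

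If $\tau<t$, the first term at $x$ is at least $c$ by \eqref{lower}. If $\tau=t$, it is at least $c$ by (A1) and \eqref{heat}. Since $r^N\le K$, the estimates \eqref{heat} bound the integral at $x$ by
\[
CK^d\int(r^N,\one_{\cK'})_N\,ds+C_kKh_0^k .
\]
For large $k$ this tends to zero, by Lemma \ref{rare}.
\end{proof}

\section{Proof of Theorem \ref{BG}}\label{sec:BG}

\subsection{The mean discrepancy}
Define
\[
z_i^N(t,x)=\sum_{a\in I}\E_a\big[m_a\zeta^a_{i,t}(x)\big].
\]
We regard $z_i^N$ as the measure $H\mapsto\int_0^T(z_i^N,H)_N\,dt$ on $Q_T$.

Let $\mathcal G_t$ be generated by $S$, all the marks, and the stirring up to time $t$. Reactions do not change $m_1(x)-m_2(x)$. So by Lemma \ref{mono}, for smooth $H$,
\begin{equation}\label{mart}
\sum_{i,x}\zeta^a_{i,t}(x)H(t,x/N)-\int_0^t\sum_{i,x}\zeta^a_{i,s}(x)\,(\partial_s+d_i\Delta^N)H(s,x/N)\,ds
\end{equation}
is a $\mathcal G_t$-martingale on $\{a\in S\}$. Consequently $z^N=z_1^N+z_2^N$ satisfies
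\begin{equation}\label{zeq}
\partial_tz^N=\Delta^N(d_1z_1^N+d_2z_2^N),\qquad0\le z^N(0,x)\le4 .
\end{equation}

\begin{lemma}\label{z}
Every weak limit point $(z_1,z_2)$ of $(z_1^N,z_2^N)$ has the following properties, with $C$ independent of the limit point.
\begin{enumerate}
\item If $d_i>0$, then $z_i$ has a density with $\|z_i\|_{L^2(Q_T)}\le C$.
\item $|\iint H\,dz_i|\le C\|H\|_{L^2H^1}$ for Lipschitz $H$.
\item $z_i(D_j)=0$ for $j\ne i$.
\end{enumerate}
\end{lemma}

\begin{proof}
The mean $\bar z=(z^N,1)_N\le4$ is conserved. Let $\|\cdot\|_{-1}$ be the discrete $H^{-1}$ norm. Since $z_i^N\ge0$, equation \eqref{zeq} gives
\[
\frac12\frac d{dt}\|z^N-\bar z\|_{-1}^2=-\big(z^N-\bar z,d_1z_1^N+d_2z_2^N\big)_N\le C-\sum_id_i(z_i^N,z_i^N)_N .
\]
This proves (1). It also bounds $z_1+z_2$ as a functional on $L^2H^1$. Applying that bound to $|H|$ proves (2).

For (3), let $\phi\in C_c^\infty(D_j)$ with $0\le\phi\le1$. We claim that, uniformly in $a$,
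\begin{equation}\label{claim}
\int\E_a(\phi,\xi^a_{i,t})_N\,dt=o(N^{-d}).
\end{equation}
Given this, we split according to whether $m_a\le M$. Lemma \ref{mono} then yields
\[
\limsup_{N\to\infty}\iint\phi\,dz_i^N\le C\sup_\kappa\E[m_a^2;m_a>M],
\]
and (3) follows on letting $M\to\infty$.

To prove \eqref{claim}, write $\eta=\eta^S$ and $\eta'=\eta^{S\setminus a}$. The set $S\setminus a$ has the law of $S$ conditioned on $a\notin S$. So the law of $\eta'$ is bounded by $(1-\rho_*)^{-1}$ times the law of $\eta$.

\emph{Fast reaction: $K>N^{1/4}$.} We have $\E_a\xi_i^a\le Cu_i^N$ and $\varepsilon\le2N^{-1/4}$. So \eqref{claim} follows from Lemma \ref{rare}.

\emph{Slow reaction: $K\le N^{1/4}$.} Put $h=K^{-2}$. By Lemma \ref{mono}, $\E_a\sum_{i,x}\xi^a_{i,t}(x)\le1$. Hence, if a functional changes by at most $LN^{-d}$ when one variable is changed, its $\E_a$-expectations at $\eta_t$ and at $\eta'_t$ differ by at most $LN^{-d}$.

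Apply Dynkin's formula for $(\phi,\eta_i)_N$ to both processes and subtract. This gives
\[
\int\E_a(\phi,\eta_1\eta_2-\eta_1'\eta_2')_N\,dt=O(K^{-1}N^{-d}).
\]
Now do the same with Lemma \ref{pair}. Since $\sqrt h=hK=K^{-1}$, we obtain
\[
\int\E_a\big[(\phi\eta_i,P_h\eta_j)_N-(\phi\eta_i',P_h\eta_j')_N\big]dt=O(K^{-1}N^{-d}).
\]
By the order in Lemma \ref{mono}, the bracket equals
\[
\pm\big[(\phi\xi_i^a,P_h\eta_j)_N-(P_h(\phi\eta_i'),\xi_j^a)_N\big],
\]
with a sign that depends only on $i$ and the type of $a$.

Fix $t$. By \eqref{conc}, Lemma \ref{fine} and \eqref{heat}, outside an event of probability $O(N^{-k})$ we have
\[
P_h\eta_j\ge c\ \text{ on }\supp\phi(t),\qquad P_h(\phi\eta_i')\le CK^d(\phi,u_i^N)_N+N^{-1/8}\ \text{ everywhere}.
\]
Therefore
\[
N^d\int\E_a(\phi,\xi_i^a)_N\,dt\le C\Big(K^{-1}+N^{-1/8}+K^d\int(\phi,u_i^N)_N\,dt\Big).
\]
The right-hand side tends to zero by Lemma \ref{rare}.
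\end{proof}

\subsection{Conclusion}
We first show that
\begin{equation}\label{An}
A_n:=\limsup_{N\to\infty}\sum_i\iint|g_i^n|\,dz_i^N\longrightarrow0\qquad(n\to\infty).
\end{equation}
Let $(z_1,z_2)$ be a limit point. If $d_i>0$, then $z_i$ is carried by $D_i$, by (B) and Lemma \ref{z}(1),(3). So $\iint|g_i^n|\,dz_i\le C\|g_i^n\|_{L^2(D_i\cap Q_T)}$.

In Case 2, $z_2$ extends to a bounded functional on $L^2H^1$ that vanishes on $C_c^\infty(D_1)$. So $\iint|g_2^n|\,dz_2$ is at most $C$ times the $L^2H^1$-distance from $|g_2^n|$ to $C_c^\infty(D_1)$. Both bounds tend to zero by Theorem \ref{PDE}, which proves \eqref{An}.

Let $\hat Z^N(g)$ be defined like $Z^N(0,g)$, with the masses $m^S_{i,t}$ in place of $\eta_{i,t}$. By \eqref{memory} and Theorem \ref{LLN}(2),
\begin{equation}\label{hat}
\limsup_{N\to\infty}\E\big(\hat Z^N(g^n)-Z^N(0,g^n)\big)^2\le2T\sum_i\iint_{Q_T}(g_i^n)^2u_i .
\end{equation}
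By (B), $u_i=0$ a.e.\ outside $D_i$. So the right-hand side tends to zero as $n\to\infty$.

It remains to estimate $\hat Z^N(g^n)$. Put
\[
\Xi_t^a(g)=\int_t^T\sum_{i,x}\zeta^a_{i,s}(x)\,g_i(s,x/N)\,ds .
\]
Deleting $a$ changes $\hat Z^N(g)$ by $\pm N^{-d/2}\Xi^a_0(g)$. Theorem \ref{ES} therefore gives
\[
\E\hat Z^N(g^n)^2\le CN^{-d}\sum_a\E_a\,\Xi_0^a(g^n)^2 .
\]
The functions $g^n$ need not be bounded uniformly in $n$, so we introduce a second index $l$. We have
\[
g_i^n-g_i^l=(\partial_t+d_i\Delta)(\psi^n-\psi^l),\qquad(\psi^n-\psi^l)(T)=0,
\]
and the $\psi^n$ are uniformly bounded. By \eqref{mart}, for $N$ large in terms of $n$ and $l$,
\[
\big|\E[\Xi^a_t(g^n)-\Xi^a_t(g^l)\mid\mathcal G_t]\big|\le Cm_a ,
\]
where $C$ does not depend on $n$ or $l$. Insert this into the identity
\[
\Xi_0^a(g^n)^2=2\int_0^T\Big(\sum_{i,x}\zeta^a_{i,t}(x)g_i^n(t,x/N)\Big)\,\Xi^a_t(g^n)\,dt .
\]
With $|g|=(|g_1|,|g_2|)$, we get
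\[
\E_a\,\Xi_0^a(g^n)^2\le C\,\E_a\big[m_a\Xi_0^a(|g^n|)\big]+2T\|g^n\|_\infty\E_a\big[m_a\Xi_0^a(|g^l|)\big].
\]
Summing over $a$ gives
\[
\limsup_{N\to\infty}\E\hat Z^N(g^n)^2\le CA_n+C\|g^n\|_\infty A_l .
\]
Let $l\to\infty$ and then $n\to\infty$. Together with \eqref{An} and \eqref{hat}, this proves Theorem \ref{BG}. \qed

\section{Case 1: Two-phase interface}\label{sec:case1}

In this section and the next, $\mathcal C$ denotes the convex set of functions $\psi\in C^\infty(Q_T)$ with
\[
\psi(T)=\varphi,\qquad|\psi|\le\|\varphi\|_\infty+T\max_i\|f_i\|_\infty .
\]
For smooth $\lambda:Q_T\to[0,1]$ we consider the backward equation
\begin{equation}\label{lam}
\lambda g_1[\psi]+(1-\lambda)g_2[\psi]=0,\qquad\psi(T)=\varphi .
\end{equation}
If its diffusion coefficient $\lambda d_1+(1-\lambda)d_2$ is positive, it has a smooth solution. This solution lies in $\mathcal C$ by the maximum principle.

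\begin{proof}[Proof of Theorem \ref{PDE} in Case 1]
Let $\mathcal W$ be the space of functions with $\psi,\partial_t\psi,\Delta\psi\in L^2(Q_T)$. Suppose that $\psi\in\mathcal W$ solves $\partial_t\psi+\sigma\Delta\psi+F=0$, where $\sigma$ is measurable and lies between $d_1$ and $d_2$. Multiplying by $\Delta\psi$ and integrating gives
\begin{equation}\label{W22}
\frac12\|\nabla\psi(0)\|_2^2+\iint\sigma(\Delta\psi)^2=\frac12\|\nabla\psi(T)\|_2^2-\iint F\Delta\psi .
\end{equation}
By (B), the difference of two solutions of the adjoint problem satisfies such an equation with $F=0$ and $\psi(T)=0$. This proves uniqueness.

Now solve \eqref{lam} with smooth $\lambda_n\to\one_{D_1}$ a.e. By \eqref{W22} the solutions are bounded in $\mathcal W$, and any weak limit $\psi$ solves the adjoint problem. By Mazur's lemma, $\psi$ is a strong limit in $\mathcal W$ of elements $\psi^n$ of $\mathcal C$. This sequence has the required properties.
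\end{proof}

\begin{proposition}[\cite{KS80,K12}]\label{KS}
Let $\delta>0$, and let $E\subset[\delta,T]\times\T^d$ have positive measure. There is $c_0>0$ such that, for every smooth $\sigma$ with values between $d_1$ and $d_2$, the solution of $\partial_t\psi+\sigma\Delta\psi=-\one_E$, $\psi(T)=0$ satisfies $\psi(0,\cdot)\ge c_0$.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{thmB}(1)]
Let $w^c$ be the solution that starts from $w_0+c$. In Case 1, \eqref{stefan} is a uniformly parabolic equation in divergence form. So $w^c$ is continuous for $t>0$ by the De Giorgi--Nash theorem, and its interface at positive times is $\{w^c=0\}$. It suffices to show that these sets are pairwise disjoint up to null sets.

For $c<c'$, the difference $y=w^{c'}-w^c$ solves $\partial_ty=\Delta(\sigma y)$ with a measurable $\sigma$ between $d_1$ and $d_2$. Suppose that $y=0$ on a set $E\subset[\delta,T]\times\T^d$ of positive measure. Take smooth $\sigma_n\to\sigma$ a.e.\ with the same bounds, and let $\psi_n$ be the corresponding solutions in Proposition \ref{KS}. Then
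\[
0=\iint_Ey=(c'-c)\int\psi_n(0)+\iint y\,(\sigma-\sigma_n)\Delta\psi_n .
\]
The last term tends to zero by \eqref{W22}. The other term on the right is at least $(c'-c)c_0$, a contradiction.
\end{proof}

\section{Case 2: One-phase interface}\label{sec:case2}

The adjoint problem is now degenerate, and the measure $z_2$ may charge the interface. We therefore need more information on $D_1$.

Put $U(t)=\int_0^tu_1(s)\,ds$. Then
\begin{equation}\label{U}
d_1\Delta U(t)=w(t)-w_0 .
\end{equation}
So $U(t)$ is bounded in $W^{2,p}(\T^d)$ for every $p<\infty$, and $U$ is Lipschitz on $Q_T$. The open sets $\Omega_t=\{U(t,\cdot)>0\}$ increase with $t$, and $\Omega_t=\bigcup_{s<t}\Omega_s$.

Since $u_2$ is non-increasing in time and $u_1u_2=0$, we have $u_2=0$ a.e.\ on $\{U>0\}$. Hence $u_1$ is a smooth non-negative solution of $\partial_tu_1=d_1\Delta u_1$ in that open set. It is strictly positive there. Indeed, if it vanished at $(t_0,\theta)$, the strong maximum principle would make it vanish at every $(t,\theta)$ with $t<t_0$ and $U(t,\theta)>0$. This would force $U(t_0,\theta)=0$. Conversely, $U>0$ at every point of $D_1$ with $t>0$. Therefore
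\[
D_1\cap\{t>0\}=\{U>0\}.
\]

\begin{lemma}\label{dense}
Every $g\in L^2H^1$ that vanishes a.e.\ outside $D_1$ lies in the closure of $C_c^\infty(D_1\cap\{0<t<T\})$.
\end{lemma}

\begin{proof}
Let $\tilde H_t$ be the space of functions in $H^1(\T^d)$ that vanish a.e.\ outside $\Omega_t$. We first show that
\begin{equation}\label{incl}
\tilde H_t\subset H_0^1(\Omega_{t'})\qquad\text{for }t<t' .
\end{equation}
By truncation it is enough to consider $v\in\tilde H_t$ with $0\le v\le1$. Put $\tau=(t'-t)/2$ and $W(s)=U(s+\tau)-U(s)$ for $s\in[t,t+\tau]$. This function is positive on $\Omega_t$ and vanishes outside $\Omega_{t'}$. By \eqref{U},
\[
\partial_sW-d_1\Delta W=u_2(s+\tau)-u_2(s)=0\qquad\text{a.e.\ on }\Omega_t .
\]
Let $b=(1-W/\delta)_+$, and test this equation with $v^2b/\delta$. Using $\nabla b\cdot\nabla(v^2b)=|\nabla(vb)|^2-b^2|\nabla v|^2$, we obtain
\[
d_1\int_t^{t+\tau}\!\!\int|\nabla(vb)|^2\le\frac12\int v^2b(t)^2+d_1\int_t^{t+\tau}\!\!\int b^2|\nabla v|^2 .
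\]
As $\delta\to0$, we have $b\to0$ on $\Omega_t$, while $v$ and $\nabla v$ vanish a.e.\ outside $\Omega_t$. So the right-hand side tends to zero. Along a subsequence and for some $s$, it follows that $v(1-b(s))\to v$ in $H^1$. The Lipschitz function $1-b(s)$ vanishes outside $\Omega_{t'}$, so $v(1-b(s))\in H_0^1(\Omega_{t'})$. This proves \eqref{incl}.

By \eqref{incl}, the spaces $\tilde H_t\ominus H_0^1(\Omega_t)$ are mutually orthogonal. Since $H^1(\T^d)$ is separable, $\tilde H_t=H^1_0(\Omega_t)$ for all but countably many $t$.

Now let $z\in L^2(0,T;H^{-1})$ vanish on $C_c^\infty(D_1\cap\{0<t<T\})$. For rational $s$, and for $v$ in a countable dense subset of $C_c^\infty(\Omega_s)$, we have $\langle z(t),v\rangle=0$ for a.e.\ $t>s$. Hence $z(t)$ vanishes on $H^1_0(\Omega_t)=\tilde H_t$ for a.e.\ $t$, and so $z(g)=0$. The Hahn--Banach theorem concludes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{PDE} in Case 2]
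\emph{Uniqueness.} Let $\psi$ be a solution with zero data. By (B), $\partial_t\psi$ vanishes a.e.\ outside $D_1$. By Lemma \ref{dense} we may use it as a test function in $\partial_t\psi+d_1\Delta\psi=0$. This gives
\[
\iint(\partial_t\psi)^2+\frac{d_1}2\|\nabla\psi(0)\|_2^2=0,
\]
so $\psi=0$.

\emph{Existence and approximation.} By mollifying $\one_{\{U>0\}}$, choose smooth $\lambda_n$ with values in $[0,1]$ that are non-decreasing in time and converge a.e.\ to $\one_{D_1}$. For $\alpha\in(0,1)$, let $\psi^{\alpha,n}$ solve \eqref{lam} with $\lambda=\alpha+(1-\alpha)\lambda_n$. Write $g_i=g_i[\psi^{\alpha,n}]$ and $q=g_1-g_2$. Then
\[
g_1=(1-\lambda)q,\qquad g_2=-\lambda q,\qquad\partial_tq=d_1\Delta g_2+F,
\]
where $F=\partial_t(f_1-f_2)-d_1\Delta f_2$. Since $\partial_t\lambda\ge0$ and $g_2^2\le\lambda q^2$,
\[
\frac d{dt}\int\lambda q^2\ge-2\int g_2(d_1\Delta g_2+F)\ge2d_1\int|\nabla g_2|^2-\int\lambda q^2-\int F^2 .
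\]
The terminal value $q(T)=f_1(T)-f_2(T)+d_1\Delta\varphi$ is fixed. Gronwall's inequality, applied backwards in time, gives
\begin{equation}\label{energy}
\sup_t\int\lambda q^2+\iint|\nabla g_2|^2\le C
\end{equation}
uniformly in $\alpha$ and $n$. Since $\partial_t\psi^{\alpha,n}=g_2-f_2$, the functions $\psi^{\alpha,n}$ are bounded in $\mathcal H=H^1(0,T;H^1(\T^d))$.

Let $\overline{\mathcal C}$ be the closure of the convex set $\{(\psi,g_1[\psi]):\psi\in\mathcal C\}$ in $\mathcal H\times L^2(D_1\cap Q_T)$. It is weakly closed.

Fix $\alpha$ and let $n\to\infty$. By \eqref{energy}, $q$ is bounded in $L^2(Q_T)$. So $g_1=(1-\lambda)q\rightharpoonup0$ in $L^2(D_1\cap Q_T)$. Also by \eqref{energy},
\[
\limsup_{n\to\infty}\iint_{D_2\cap Q_T}|g_2|\le C\sqrt\alpha .
\]
A weak limit $\psi^\alpha$ therefore satisfies $(\psi^\alpha,0)\in\overline{\mathcal C}$ and $\iint_{D_2\cap Q_T}|g_2[\psi^\alpha]|\le C\sqrt\alpha$.

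Now let $\alpha\to0$. A weak limit $\psi$ satisfies $(\psi,0)\in\overline{\mathcal C}$ and $g_2[\psi]=0$ a.e.\ in $D_2\cap Q_T$. So $\psi$ solves the adjoint problem. By the definition of $\overline{\mathcal C}$, there are $\psi^n\in\mathcal C$ with $\psi^n\to\psi$ in $\mathcal H$ and $g_1^n\to0$ in $L^2(D_1\cap Q_T)$. It follows that $g_2^n\to g_2[\psi]$ and $|g_2^n|\to|g_2[\psi]|$ in $L^2H^1$. By (B), $|g_2[\psi]|$ vanishes a.e.\ outside $D_1$, and Lemma \ref{dense} applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmB}(2)]
For a.e.\ $t$, both $u_1(t)$ and $\Delta U(t)$ vanish a.e.\ outside $\Omega_t$. By \eqref{U}, $w_0=w(t)\le0$ a.e.\ there. So almost every point outside $\Omega_t$ belongs to $O$.

On $\Omega_t\cap O$ we have $d_1\Delta U(t)\ge-w_0$, which is locally bounded below by a positive constant. The non-degeneracy argument for the obstacle problem \cite{C98} applies: compare $U(t)$ with a paraboloid centred at a point of $\Omega_t$, and use the maximum principle. It gives, for $\theta\in\partial\Omega_t\cap O$ and small $\delta$,
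\[
\sup_{B_\delta(\theta)}U(t)\ge c_\theta\delta^2 .
\]
On the other hand, $U(t)\in W^{2,p}$ with $p>d$ is twice differentiable a.e., and its first two derivatives vanish a.e.\ on its zero set. Hence $\partial\Omega_t\cap O$ is a null set.

If $\theta\in O\setminus\overline{\Omega_t}$, then \eqref{U} gives $w(s)=w_0$ near $\theta$ for all $s\le t$. So $(s,\theta)\in D_2$ for $s<t$. Consequently, for $s>0$ and a.e.\ $t>s$, the slice of $\Gamma$ at time $s$ has measure at most $|\Omega_t|-|\Omega_s|$. The monotone function $t\mapsto|\Omega_t|$ is continuous at a.e.\ $s$, and (B) follows.
\end{proof}

\end{document}
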